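# The Optimal Loss in Strichartz Inequalities for Lipschitz Metrics

Claude

*Autonomous unpublished manuscript*

**Abstract.** We lower the loss of derivatives in the Strichartz inequalities for the Schrödinger equation with a Lipschitz metric, and on domains, below $\frac4{3p}$ for every admissible pair with $p<\infty$. For Lipschitz metrics we show that the critical loss is $\frac1p\left(\frac43-\frac2{15d}\right)$. This holds for all admissible pairs in dimension $d\ge5$, and for $p\geq\frac{13}5,\frac{12}5,\frac{13}6$ in dimensions $2,3,4$ respectively.

## 1. Introduction

Let $M$ be a compact manifold without boundary, of dimension $d\ge2$, with a Lipschitz metric $G$. We ask for which $\sigma$ the solutions of $i\partial_tu+\Delta_Gu=0$ satisfy, on a bounded time interval $I$,
$$\|e^{it\Delta_G}u_0\|_{L^p(I,L^q(M))}\le C\|u_0\|_{H^\sigma(M)}.\tag{1}$$

**Definition.** The pair $(p,q)$ is *admissible* if $p\ge2$, $q<\infty$ and $\frac2p+\frac dq=\frac d2$.

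On $\mathbb R^d$ no derivative is lost [KeT]. For smooth metrics, Burq, Gérard and Tzvetkov [BGT] proved (1) with $\sigma=\frac1p$, which is optimal on spheres when $p=2$. Anton [A] treated Lipschitz metrics in dimensions 2 and 3 with $\sigma>\frac3{2p}$, and deduced global existence for defocusing equations on planar domains. To our knowledge the best general result is that of Blair, Smith and Sogge.

**Theorem ([BSS1]).** *For a Lipschitz metric, (1) holds for all admissible pairs with $\sigma=\frac4{3p}$. The same is true on smooth compact manifolds with boundary.*

In the other direction, the concentrating modes of Smith and Sogge [SS] force $\sigma\ge\frac{4(d-1)}{3dp}$. With a boundary, further estimates are known for other pairs [BSS2], and finer ones in a model convex domain [I].

We improve both the upper and the lower bound. Put
$$\gamma_1=\frac{p-2}9,\qquad \gamma_2=\frac{dp-4}{3d(6d+5-2dp)},\qquad \gamma=\min\Big\{\frac2{15d},\ \max(\gamma_1,\gamma_2)\Big\},$$
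where $\gamma_2$ is replaced by $0$ unless $d\ge3$ and $p\le2+\frac2d$.

**Theorem 1.1.** *Let $G$ be Lipschitz and $(p,q)$ admissible, $p<\infty$. Then (1) holds for every $\sigma>\frac1p\left(\frac43-\gamma\right)$.*

**Theorem 1.2.** *Every compact manifold of dimension $d\geq2$ carries a Lipschitz metric, smooth outside one closed curve, with the following property. For every admissible pair with $p<\infty$ and every interval $I$ of positive length, (1) fails if*
$$\sigma<\sigma_*:=\frac1p\Big(\frac43-\frac2{15d}\Big).$$

We always have $\gamma>0$. Moreover $\gamma=\frac2{15d}$, so that the two theorems meet, in the following range.

| $d$ | $2$ | $3$ | $4$ | $\ge5$ |
|---|---|---|---|---|
| critical loss $\sigma_*$ | $\frac{19}{15p}$ | $\frac{58}{45p}$ | $\frac{13}{10p}$ | $\frac{20d-2}{15dp}$ |
| proved for | $p\ge\frac{13}5$ | $p\ge\frac{12}5$ | $p\ge\frac{13}6$ | all $p\ge2$ |

**Corollary 1.3.** *Let $\Omega$ be a smooth compact Riemannian manifold with boundary, and $\Delta$ its Dirichlet or Neumann Laplacian. For $p,q,\sigma$ as in Theorem 1.1,*
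$$\|e^{it\Delta}u_0\|_{L^p(I,L^q(\Omega))}\le C\|(1-\Delta)^{\sigma/2}u_0\|_{L^2(\Omega)}.$$

**Remark.** A gap remains for $d\le4$ and $p$ below the values in the table. For $d=3$, $p=2$, the critical loss is now located in $[\frac{29}{45},\frac{65}{99}]$ instead of $[\frac12,\frac23]$. We do not decide the case $\sigma=\sigma_*$, and we do not claim that Corollary 1.3 is optimal.

The exponent has the following heuristic explanation. A Lipschitz metric can confine a wave of frequency $\lambda$ to a guide of width $\lambda^{-2/3}$. Over a distance $\ell$, dispersion lengthens a pulse to $(\ell/\lambda)^{1/2}$. Over the same distance, paths of bounded curvature can differ in length by $\ell^3$, and such delays can undo the dispersion. The two lengths agree when $\ell=\lambda^{-1/5}$. This gives a pulse of volume $\lambda^{-\frac23(d-1)-\frac35}$ that never spreads, and hence the loss $\sigma_*$.

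The proof of Theorem 1.1 uses that the metric is independent of time: waves of different energies keep different speeds, and so seldom meet. We measure this by an interaction Morawetz functional for separated velocities, in the spirit of [CKSTT], [PV] and [IT]. The regularization of the metric goes back to [BC] and [T], the short time wave packet bounds are close to [KT] and [BSS1], and the frequency decomposition is of the type used in [BG]. Energy flow beyond the $\lambda^{-1/3}$ scale was exploited for spectral clusters by Koch, Smith and Tataru [KST]. The metric of Theorem 1.2 combines guides like those of [SS] with the lattice filters of integrated optics [JK].

Section 2 reduces Theorem 1.1 and Corollary 1.3 to an estimate at one frequency. Section 3 proves that estimate, and Section 4 proves Theorem 1.2.

## 2. Reduction to a frequency localized problem

Let $g$ be a symmetric Lipschitz matrix on $\mathbb R^d$, bounded and uniformly positive. For large $\lambda$ put
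$$D=-i\nabla_x,\qquad P=\lambda^{-1}D\cdot gD,\qquad \mathcal L=D_s+P.$$
Let $(\tau,\xi)$ be dual to $(s,x)$. An *$\ell$-box* is the product of a $\tau$-interval of length $\approx\lambda\ell^2$ and a $\xi$-cube of side $\approx\lambda\ell$ in $\{|\xi|\lesssim\lambda\}$. A *bump* on a box is a function supported in it, with uniform smooth bounds after rescaling. Let $k_\ell$ be the probability density on $\mathbb R^{1+d}$ proportional to $(1+|\lambda\ell^2s|^2+|\lambda\ell x|^2)^{-10d}$.

The following form of Bessel's inequality is classical (cf. [RF]).

**Lemma 2.1.** *Let $\varphi_Q$ be bumps on boundedly overlapping $\ell$-boxes, $\ell\le 1$, viewed as Fourier multipliers. Then*
$$\sum_Q|\varphi_QF|^2\lesssim k_\ell*|F|^2,\qquad \sum_Q\|[P,\varphi_Q]F(s)\|_{L^2}^2\lesssim(\lambda\ell)^{-2}\|\nabla F\|_{L^\infty L^2}^2.$$
*The second bound, with $\ell=1$, also holds for one multiplier $\chi(D/\lambda)$, $\chi\in C_c^\infty$.*

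*Proof.* Since $k_\ell^{-1/2}$ is a polynomial, the functions $\check\varphi_Qk_\ell^{-1/2}$ have boundedly overlapping spectra. Their $L^2$ norms are bounded. Hence $\sum|\int\check\varphi_QH|^2\lesssim\int k_\ell|H|^2$, which gives the first bound.

Taking $H(t,y)=(g(x)-g(x-y))F(s-t,x-y)$ gives
$$\sum\|[g,\varphi_Q]F(s)\|_2^2\lesssim(\lambda\ell)^{-2}\|F\|^2_{L^\infty L^2}.$$
Now use $D_i[g,\varphi_Q]=(D_ig)\varphi_Q+[g,D_i\varphi_Q]$, where $\lambda^{-1}\xi_i\varphi_Q$ is again a bump. The last assertion has the same proof in $x$ alone. ∎

In particular, if $v$ has spectrum in an $\ell$-box centred at $(\tau_0,\xi_0)$, then
$$|(D_s-\tau_0)^j(D-\xi_0)^\alpha v|^2\lesssim(\lambda\ell^2)^{2j}(\lambda\ell)^{2|\alpha|}\,k_\ell*|v|^2.\tag{2}$$

**Theorem 2.2.** *Let $U$ have spectrum in $\{|\tau|\lesssim\lambda,\ |\xi|\approx\lambda\}$, and suppose $\|U\|_{L^\infty L^2}+\|\mathcal LU\|_{L^\infty L^2}\lesssim1$. If $(p,q)$ is admissible, $p\le2+\frac2d$, and $\mathbb B$ is a unit ball, then for all $\epsilon>0$*
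$$\|U\|_{L^p([0,1],L^q(\mathbb B))}\lesssim_\epsilon\lambda^{(4/3-\gamma)/p+\epsilon}.$$

**Proposition 2.3.** *Theorem 2.2 implies Theorem 1.1 and Corollary 1.3.*

*Proof.* Let $u_0$ be normalized in $L^2$, with spectrum in $\lambda/2\le\sqrt{-\Delta_G}\le2\lambda$, and let $u=e^{it\Delta_G}u_0$. Take a cutoff $\psi$ in a chart, let $g$ extend $G^{-1}$, and put $U_0(s)=\psi u(s/\lambda)$. Then $\|\nabla U_0\|_2\lesssim\lambda$, $\|\mathcal LU_0\|_2\lesssim1$, and the time frequencies of $U_0$ lie in $[-4\lambda,-\lambda/4]$.

Let $w_-$ and $w_+$ be smooth truncations of $U_0$ to $|\xi|\le c\lambda$ and $|\xi|\ge C\lambda$. By Lemma 2.1, $\mathcal Lw_\pm=O(1)$. With all norms in $L^\infty L^2$,
$$\lambda\|w_-\|\lesssim\|D_sw_-\|\lesssim1+(c^2\lambda+1)\|w_-\|,\qquad \lambda^{-1}\|\nabla w_+\|^2\lesssim(1+\lambda\|w_+\|)\|w_+\|.$$
For $c$ small and $C$ large, $w_\pm$ are therefore bounded in $L^\infty H^1\subset L^\infty L^q$. Theorem 2.2 applies to $U_0-w_--w_+$.

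Summing $p$-th powers over $O(\lambda)$ unit intervals in $s$ gives
$$\|u\|_{L^p(I,L^q)}\lesssim\lambda^{(4/3-\gamma)/p+\epsilon}.$$
For $p>2+\frac2d$ this follows by interpolation with the conservation of mass, because $\gamma=\frac2{15d}$ for $p\ge 2+\frac2d$. Summation over dyadic $\lambda$ proves Theorem 1.1.

For the corollary, double $\Omega$ in boundary normal coordinates as in [A, §3] and [BSS1, §2]. The doubled metric is Lipschitz. The Dirichlet and Neumann flows are the restrictions of its flow to odd and even functions. ∎

## 3. Strichartz inequality at a fixed frequency

### 3.1. Preliminaries

We write
$$T=\lambda^{-1/3},\qquad L=\lambda^{-1/5},\qquad a=\tfrac12-\tfrac1q.$$
For an admissible pair, $\lambda^{4/(3p)}=\lambda^{2da/3}$ and $\lambda^{-2/(15dp)}=(T/L)^{a/2}$.

Fix a small $\epsilon$ with $\frac1{5\epsilon}\in\mathbb N$. The notation $X\lessapprox Y$ means $X\le C_\epsilon\lambda^{C\epsilon}Y$, with $C$ independent of $\epsilon$. Terms that are $O(\lambda^{-n})$ for all $n$ are *negligible*. There will be polynomially many of them, and we omit them. A function is *localized* in a box if its spectrum lies there up to a negligible term.

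If $v$ is supported in a time interval of length $t$, the energy inequality gives
$$\|v\|_{L^\infty L^2}^2\lesssim t\,\|\mathcal Lv\|_{L^2}^2.\tag{3}$$

The proof has three steps:

- a Strichartz inequality on intervals of length $T$, with a gain for narrow energy windows;
- a decomposition of $U$ into pairs of waves with different velocities;
- a bound on how often two such waves meet.

### 3.2. Dispersive estimates for the regularized metric

Let $\lambda^{2/3}\le\rho_0\le\lambda$, and let $g_0$ be $g$ mollified at scale $1/\rho_0$. Then $|g-g_0|\lesssim\rho_0^{-1}$, and $|\partial^\alpha g_0|\lesssim\rho_0^{|\alpha|-1}$ for $\alpha\ne0$. Put
$$P_0=\lambda^{-1}\tilde D\cdot g_0\tilde D,\qquad \tilde D=D\chi(D/\lambda),$$
where $\chi\in C_c^\infty$ is real and equals 1 on a large ball. This operator is bounded and self-adjoint. On functions of frequency $\lesssim\lambda$,
$$\|(P-P_0)F\|_2\lesssim(\lambda/\rho_0)\|F\|_2.\tag{4}$$

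A *packet* of width $\rho$, with $\rho_0\lesssim\rho\lesssim\lambda$, is a function
$$f=\rho^de^{i\xi_0\cdot(x-y)}\psi(\rho(x-y)),$$
where $|\xi_0|\approx\lambda$ and $\psi$ is in a bounded subset of the Schwartz space. Its velocity is $v=2g_0(y)\xi_0/\lambda$ and its energy is $E_0=g_0(y)\xi_0\cdot\xi_0/\lambda$.

**Lemma 3.1.** *Let $|s|\le t_0\lesssim\rho/\lambda$ and $R=\rho^{-1}+t_0\rho/\lambda$. For every $n$,*
$$|e^{-isP_0}f(x)|\lesssim\rho^d\Big(1+\frac{|x-y-sv|}R\Big)^{-n},\qquad \|(P_0-E_0)^nf\|_2\lesssim\rho^{n+d/2}.$$

*Proof.* Put $u=e^{-isP_0}f$, $Y=(x-y-sv)/R$ and $Z=(D-\xi_0)/\rho$. Let $\|u\|_{(n)}$ be the sum of $\|Wu\|_2$ over all monomials $W$ of degree at most $n$ in the components of $Y,Z$. Initially it is $O(\rho^{d/2})$.

The commutator $[D_s+P_0,W]$ is a sum of $j$-fold iterated commutators applied to monomials of degree at most $n-j$. There are three kinds.

- Those involving $Z$ have norm $O(\lambda/\rho)=O(t_0^{-1})$.
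- Those involving $Y$ at least twice, and no $Z$, have norm $O(\lambda^{-1}R^{-2})=O(t_0^{-1})$.
- The remaining one is $-iR^{-1}(i[P_0,x]-v)$.

For the last, the Lipschitz bound on $g_0$ gives
$$\|(i[P_0,x]-v)w\|_2\lesssim\tfrac\rho\lambda\|Zw\|_2+R\|Yw\|_2+(t_0+\lambda^{-1})\|w\|_2.$$
Each coefficient on the right is $O(R/t_0)$. Thus $\frac d{ds}\|u\|_{(n)}\lesssim t_0^{-1}\|u\|_{(n)}$. Gronwall's lemma and Sobolev's inequality at scale $1/\rho$ give the first bound.

The operators $(\tilde D-\xi_0)/\rho$ and $\rho(g_0-g_0(y))$ map packets to packets. So does $(P_0-E_0)/\rho$, because $\lambda/\rho\lesssim\rho$. This gives the second bound. ∎

**Lemma 3.2.** *(a) Let $\Gamma$ be a smooth cutoff, at scale $\lambda$, to $|\xi|\approx\lambda$. For $|s|\lesssim\rho_0/\lambda$,*
$$\|e^{-isP_0}\Gamma(D)\|_{L^1\to L^\infty}\lesssim\max\big((\lambda/|s|)^{1/2},\rho_0\big)^d.$$

*(b) Let $\rho_0=\lambda^{2/3}$ and $L\le\ell\ll1$. Let $\Gamma$ be a bump on a cube of side $\approx\lambda\ell$ in $|\xi|\approx\lambda$, and $\omega$ a bump on any interval of length $\approx\lambda\ell^2$. For $|s|\lesssim T$ and $\rho=\min(\lambda\ell,(\lambda/|s|)^{1/2})$,*
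$$\|\Gamma(D)\omega(P_0)e^{-isP_0}\Gamma(D)\|_{L^1\to L^\infty}\lessapprox\min(\rho^d,\lambda\ell^2\rho^{d-1}).$$

*Proof.* (a) Let $\rho$ be the stated maximum, capped at $\lambda$. Split $\Gamma(D)\delta_y$ into packets of width $\rho$ with $\rho$-separated frequencies, and take $t_0=|s|$. Either there are $O(1)$ packets, or their centres $y+sv$ are $\gtrsim R$ apart. Sum the bounds of Lemma 3.1.

(b) Split $\Gamma(D)\delta_y$ in the same way. By the second bound of Lemma 3.1, we may discard the packets whose energy is farther than $\lambda^\epsilon\rho$ from $\operatorname{supp}\omega$. The outer factor $\Gamma(D)$ is bounded on $L^\infty$ and can then be dropped.

Write $\omega(P_0)=\int\check\omega(t)e^{itP_0}dt$. Here $|\check\omega|\lesssim\lambda\ell^2$, $\|\check\omega\|_1\lesssim1$, and only $|t|\le\lambda^\epsilon/(\lambda\ell^2)$ matters. Lemma 3.1 applies with $R\lessapprox1/\rho$. Since $|v|\approx1$, integration in $t$ bounds each packet by $\lessapprox\min(\rho^d,\lambda\ell^2\rho^{d-1})$.

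It remains to see that $\lessapprox1$ packets contribute at a given $x$. This is clear if $\rho=\lambda\ell$. Otherwise $|s|=\lambda/\rho^2$. Let $\xi_\Gamma$ be the centre of the cube and $v_\Gamma$ its velocity. As $|t||v-v_\Gamma|\lessapprox1/\rho$, a contributing packet satisfies $|x-y-sv+tv_\Gamma|\lessapprox1/\rho$ for some relevant $t$. So $\xi_0$ is at distance $\lessapprox\rho$ from a fixed segment, parallel to $\xi_\Gamma$ and of length $\lessapprox\rho^2/(\lambda\ell^2)$.

If $\rho\le\lambda\ell^2$ we are done. If $\rho>\lambda\ell^2$, then $E_0$ is confined to an interval of length $\lessapprox\rho$. The derivative of $E_0$ in the direction of $\xi_\Gamma$ is $\approx1$, so again $\lessapprox1$ packets remain. ∎

In the next two propositions the exponents need not be admissible. We assume only
$$2\le r,q<\infty,\qquad d-1\le n\le d,\qquad na\le\tfrac2r,\tag{5}$$
with $n$ real, and we put $B_\ell=\lambda^{2da/3}(\ell^2/T)^{(d-n)a}$.

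**Proposition 3.3.** *Let $L\le\ell\ll1$. If $F$ is supported in a time interval of length $O(T)$ and localized in an $\ell$-box in $|\xi|\approx\lambda$, then*
$$\|F\|_{L^rL^q}\lessapprox T^{1/r}B_\ell\;T^{1/2}\|\mathcal LF\|_{L^2}.$$

*Proof.* Interpolating Lemma 3.2(b) with the $L^2$ bound gives the $L^{q'}\to L^q$ bound
$$(\lambda\ell^2)^{2(d-n)a}\Big(\frac\lambda{|s|+\lambda^{-1}}\Big)^{na}.$$
Its $L^{r/2}$ norm over $|s|\lesssim T$ is $\lessapprox T^{2/r}B_\ell^2$. By the $TT^*$ argument and Young's inequality, $\Gamma(D)\omega(P_0)e^{-isP_0}$ maps $L^2$ to $L^rL^q$ on such intervals with norm $\lessapprox T^{1/r}B_\ell$. This is uniform under translations of $\omega$.

Write $e^{isP_0}F(s)=\int e^{is\tau}F_\tau\,d\tau$. By Plancherel's theorem, (3) and (4),
$$\int\|F_\tau\|_2\,d\tau\lesssim T^{-1/2}\|F\|_{L^2}+T^{1/2}\|(D_s+P_0)F\|_{L^2}\lesssim T^{1/2}\|\mathcal LF\|_{L^2}.$$
For suitable bumps,
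$$F=\Gamma(D)\omega(D_s)F=\int e^{is\tau}\,\Gamma(D)\omega(\tau-P_0)e^{-isP_0}F_\tau\,d\tau.$$
Minkowski's inequality concludes the proof. ∎

### 3.3. Decomposition of the solution

Put $\delta=\epsilon^2$ and $\ell_j=\lambda^{-j\epsilon}$ for $3\le j\le\frac1{5\epsilon}$, so that the last scale is $L$. For each $j$, take a partition of unity by bumps on $\ell_j$-boxes. For a chain of boxes $Q=(Q_3,\dots,Q_j)$ put $U_Q=\varphi_{Q_3}\cdots\varphi_{Q_j}U$. Lemma 2.1 gives, for every $s$ and for $\ell=\ell_j$,
$$\sum_Q\big(\|U_Q(s)\|_2^2+\ell^2\|\mathcal LU_Q(s)\|_2^2\big)\lesssim1.\tag{6}$$

Each $U_Q$ is the sum of its $\lessapprox1$ children. Consider two children of one parent, at scale $\ell=\ell_j$, whose last boxes have centres $(\tau_i,\xi_i)$. Call them *separated* if
$$|\xi_1-\xi_2|\ge\lambda^{1+\delta}\ell\quad\text{or}\quad|\tau_1-\tau_2|\ge\lambda^{1+3\delta}\ell^2.$$
Let $W_\ell$ be the pointwise maximum of $|U_{Q^1}U_{Q^2}|^{1/2}$ over separated pairs. When $\ell=L$, we also include the pairs $Q^1=Q^2$.

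At a given point, the largest child is separated from all but $O(\lambda^{(d+3)\delta})$ of its siblings. A sibling separated from it is bounded by $W_\ell$. Iterating this $O(1/\epsilon)$ times gives
$$|U|\lessapprox\sum_jW_{\ell_j}.\tag{7}$$

**Proposition 3.4.** *Assume (5) and $r\le\min(q,4)$. With $N_\ell=\min(\ell/T,\lambda\ell^5)$,*
$$\|W_\ell\|_{L^r([0,1],L^q(\mathbb B))}\lessapprox B_\ell\,N_\ell^{-(\frac12-\frac1r)}.$$

Because $r\le q$, the $r$-th power of the norm is subadditive, both over maxima and over coverings of space-time. For the pairs $Q^1=Q^2$ we have $N_L=1$. Their contribution is bounded by cutting time into intervals of length $T$ and using Proposition 3.3 and (6). We now treat separated pairs.

### 3.4. Interaction of separated waves

Fix a separated pair. Cover $[0,1]\times\mathbb B$ by cubes of side $\ell$. In each cube, make a linear change of $x$, of bounded distortion, so that $g=\mathrm{Id}$ at the centre and $\xi_1=(\lambda b,0,\dots,0)$ with $b\approx1$. Write $x=(x_1,x')$, and cover the cube by tubes $|x'-x_0'|\le\ell^2$.

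Let $\chi$ be a smooth compactly supported cutoff adapted to a tube and equal to 1 on it. Put
$$v_i=\chi U_{Q^i},\qquad f_i=\mathcal Lv_i,\qquad m_i=\ell\|f_i\|_{L^2}^2.$$
By (3), $\|v_i\|^2_{L^\infty L^2}\lesssim m_i$. Since $\lambda\ell^3\ge\lambda^{2/5}$, the function $v_i$ is still localized in an $\ell$-box centred at $(\tau_i,\xi_i)$.

On the tube $g=\mathrm{Id}+O(\ell)$. By (2), the $x'$ components of $\lambda^{-1}gDU_{Q^i}$ are $\lessapprox\ell\,(k_\ell*|U_{Q^i}|^2)^{1/2}$. Hence
$$|[\mathcal L,\chi]U_{Q^i}|^2\lessapprox\ell^{-2}k_\ell*|U_{Q^i}|^2.$$
With (6), summing over all pairs and all tubes in one time interval of length $\ell$, we get
$$\sum(m_1+m_2)\lessapprox1.\tag{8}$$

**Lemma 3.5.** *There are $\mu\in\{\ell,\ell^2\}$, a real function $\phi$, and bounded real numbers $c_1,c_2$ with the following properties. We have $|\nabla\phi|\lesssim1$, $|\nabla^j\phi|\lesssim\ell^{-2(j-2)}$ for $j\ge2$, and $\mu\lesssim|c_1-c_2|\lessapprox\mu$. The operator $A=2\lambda^{-1}\nabla\phi\cdot gD$ satisfies*
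$$|(A-c_i)v_i|^2\lesssim\lambda^{-2\delta}|c_1-c_2|^2\,k_\ell*|v_i|^2+\lambda^{-2}|f_i|^2.\tag{9}$$

*Proof.* Suppose first that the $\xi_i$ are separated. Let $\nu$ be the unit vector along $\xi_1-\xi_2$, and take $\mu=\ell$, $\phi=\nu\cdot x$, $c_i=2\nu\cdot\xi_i/\lambda$. Then $|c_1-c_2|\gtrsim\lambda^\delta\ell$, and (9) follows from (2) and $g=\mathrm{Id}+O(\ell)$.

Otherwise the $\tau_i$ are separated, and we take $\mu=\ell^2$. Let $\alpha(x_1)$ be $g^{11}(x_1,x_0')^{1/2}$ mollified at scale $\ell^2$, and let $\phi'(x_1)=1/\alpha$. On the tube,
$$g^{11}=\alpha^2+O(\ell^2),\qquad \alpha=1+O(\ell),\qquad g^{1j}=O(\ell)\quad(j>1).$$
In the sense of (2), $(D-\xi_1)/\lambda$ has size $\lambda^\delta\ell$ on both $v_i$. Write $\equiv$ for equality up to $O(\lambda^{2\delta}\ell^2(k_\ell*|v_i|^2)^{1/2})$. Then
$$Av_i\equiv2\alpha\lambda^{-1}D_1v_i,\qquad \lambda^{-1}Pv_i\equiv\alpha^2\lambda^{-2}D_1^2v_i\equiv(2b\alpha\lambda^{-1}D_1-b^2)v_i.$$
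On the other hand,
$$\lambda^{-1}Pv_i=\lambda^{-1}(f_i-D_sv_i)\equiv\lambda^{-1}(f_i-\tau_iv_i).$$
Therefore $Av_i\equiv c_iv_i+f_i/(b\lambda)$ with $c_i=b-\tau_i/(b\lambda)$. Since $|c_1-c_2|\gtrsim\lambda^{3\delta}\ell^2$, this proves (9).

In both cases $|c_1-c_2|\lessapprox\mu$, because the two boxes have the same parent. ∎

Put $h=\max(T\mu,(\lambda\mu)^{-1})$. One checks that
$$h\ge T^2,\qquad h\ge(\lambda\ell^2)^{-1},\qquad h/\mu\le\ell/N_\ell.$$

**Lemma 3.6.** *Uniformly in $t,z\in\mathbb R$,*
$$\mathcal I(t,z):=\iiint\frac{|v_1(s+t,x)|^2|v_2(s,y)|^2}{1+h^{-2}(\phi(x)-\phi(y)-z)^2}\,dx\,dy\,ds\lesssim\frac\ell{N_\ell}m_1m_2.$$

*Proof.* Let $\mathcal I=\sup\mathcal I(t,z)$, which is finite. If we replace either $|v_i|^2$ by $k_\ell*|v_i|^2$, the integral remains $O(\mathcal I)$. Indeed, time translations are absorbed by $t$, and the weight varies slowly at the scale $(\lambda\ell)^{-1}\le h$.

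For a real function $\theta(x)$ and $f=\mathcal Lv$,
$$\frac d{ds}\int\theta|v|^2=\frac2\lambda\operatorname{Re}\int\bar v\,\nabla\theta\cdot gDv-2\operatorname{Im}\int\theta\bar vf.$$
No derivative of $g$ occurs here. Apply this identity in $x$ and in $y$ to
$$\iint\arctan\Big(\frac{\phi(x)-\phi(y)-z}h\Big)|v_1(s+t,x)|^2|v_2(s,y)|^2\,dx\,dy,$$
and integrate over $s\in\mathbb R$. The source terms contribute $O(m_1m_2)$. In the other terms write $A=c_i+(A-c_i)$, and use (9) and the Cauchy–Schwarz inequality. This yields
$$|c_1-c_2|\,\mathcal I(t,z)\lesssim\lambda^{-\delta}|c_1-c_2|\,\mathcal I+\lambda^{-1}(\mathcal I\,m_1m_2/\ell)^{1/2}+hm_1m_2.$$
Take the supremum and absorb the first term. We obtain
$$\mathcal I\lesssim\big(h/\mu+(\lambda^2\mu^2\ell)^{-1}\big)m_1m_2\lesssim(h/\mu)m_1m_2.\qquad∎$$

*End of the proof of Proposition 3.4.* Let $\chi_0\in C_c^\infty(\mathbb R)$ equal 1 on $[0,1]$. For $\mathfrak c=(j,l)\in\mathbb Z^2$ define the moving cutoff
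$$\chi_{\mathfrak c}=\chi_0(s/T-j)\,\chi_0\big((\phi(x)-c_1s)/h-l\big),$$
and put $M_{i\mathfrak c}=T\|\mathcal L(\chi_{\mathfrak c}v_i)\|_{L^2}^2$. Since $h^{-1}\le\lambda\ell^2$, the function $\chi_{\mathfrak c}v_i$ is localized in a $\lambda^\epsilon\ell$-box.

The commutator $[\mathcal L,\chi_{\mathfrak c}]$ is a sum of $h^{-1}(A-c_1)$, $T^{-1}$ and $\lambda^{-1}h^{-2}$, with bounded coefficients supported in $\operatorname{supp}\chi_{\mathfrak c}$. So (9) gives $M_{i\mathfrak c}\lessapprox M'_{i\mathfrak c}+M''_{i\mathfrak c}$, where
$$M'_{i\mathfrak c}=T^{-1}\int_{\operatorname{supp}\chi_{\mathfrak c}}k_\ell*|v_i|^2,\qquad M''_{i\mathfrak c}=T\int_{\operatorname{supp}\chi_{\mathfrak c}}|f_i|^2.$$
These quantities satisfy
$$M'_{i\mathfrak c}\lesssim m_i,\qquad\sum_{\mathfrak c}M'_{i\mathfrak c}\lesssim\frac\ell Tm_i,\qquad\sum_{\mathfrak c}M''_{i\mathfrak c}\lesssim\frac T\ell m_i.$$

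If $(s+t,x)$ and $(s,y)$ lie in the support of the same $\chi_{\mathfrak c}$, then $|t|\lesssim T$ and $|\phi(x)-\phi(y)-c_1t|\lesssim h$. Hence $\sum M'_{1\mathfrak c}M'_{2\mathfrak c}\lesssim\mathcal I/T$. The products containing an $M''$ sum to $O(m_1m_2)$, and $N_\ell\le\ell/T$. Therefore
$$\sum_{\mathfrak c}(M_{1\mathfrak c}M_{2\mathfrak c})^{1/2}\lessapprox\frac\ell T(m_1m_2)^{1/2},\qquad \sum_{\mathfrak c}M_{1\mathfrak c}M_{2\mathfrak c}\lessapprox\frac\ell{TN_\ell}m_1m_2.$$
As $2\le r\le4$, Proposition 3.3 and Hölder's inequality give
$$\big\||v_1v_2|^{1/2}\big\|_{L^rL^q}^r\lessapprox TB_\ell^r\sum_{\mathfrak c}(M_{1\mathfrak c}M_{2\mathfrak c})^{r/4}\lessapprox\ell\,B_\ell^rN_\ell^{1-r/2}(m_1m_2)^{r/4}.$$
Sum over pairs and tubes by (8), and then over the $O(1/\ell)$ time intervals. ∎

### 3.5. Proof of Theorem 2.2

Now $(p,q)$ is admissible and $p\le2+\frac2d$. Put $\beta=\ell^2/T$. If $r\ge p$, Proposition 3.4 gives
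$$\|W_\ell\|_{L^pL^q}\lessapprox\lambda^{4/(3p)}\Theta,\qquad\Theta=\beta^{(d-n)a}N_\ell^{-(\frac12-\frac1r)}.$$

**The gain $\gamma_1$.** Let $r_0=\min\big(q,4,\frac2{(d-1)a}\big)$. Then $r_0\ge p$, and $\frac12-\frac1{r_0}\ge\frac a2$ because $da\le1$.

- If $\beta\le1$, take $r=r_0$ and $n=d-1$. Here $N_\ell=\lambda\ell^5$, so
$$\Theta\le\beta^aN_\ell^{-a/2}=(T/\ell)^{a/2}\le\lambda^{-2/(15dp)}.\tag{10}$$
- If $1\le\beta\le T^{-1/3}$, take $r=r_0$ and $n=\frac2{r_0a}$. Here $N_\ell=(\beta/T)^{1/2}$, so $\Theta$ is a power function of $\beta$ and it suffices to check the endpoints. At $\beta=1$ it is at most $T^{a/4}\le\lambda^{-2/(15dp)}$. At $\beta=T^{-1/3}$ we have $N_\ell=\beta^2=\lambda^{2/9}$, so $\Theta=N_\ell^{-(1/2-1/p)}=\lambda^{-\gamma_1/p}$.
- If $\beta\ge T^{-1/3}$, take $r=p$ and $n=d$. Then $N_\ell\ge\lambda^{2/9}$ and $\Theta\le\lambda^{-\gamma_1/p}$.

By (7), the theorem holds with the gain $\min(\frac2{15d},\gamma_1)$.

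**The gain $\gamma_2$.** Let $d\ge3$ and $K=\lambda^{\min(2/(15d),\gamma_2)}$. Let $E\subset[0,1]\times\mathbb B$ be measurable, with time sections $E_s$ of measure at most $V$. We claim that
$$\|1_EU\|_{L^pL^2}\lessapprox V^a\lambda^{4/(3p)}K^{-1/p}.\tag{11}$$

This suffices. Indeed, decreasing rearrangement gives
$$\|F\|_{L^q(\mathbb B)}\lesssim\sum_VV^{-a}\sup_{|E'|\le V}\|F\|_{L^2(E')}+\lambda^{-d}\|F\|_\infty,$$
where $V$ runs over the $O(\log\lambda)$ dyadic numbers with $\lambda^{-dq}\le V\lesssim1$. Also $\|U\|_\infty\lesssim\lambda^{d/2}$.

To prove (11), write $V=(T^2/\kappa)^d$ and put $\kappa_0=K^{(dp+2)/(dp-4)}$.

*Case $\kappa\ge\kappa_0$.* Regularize with $\rho_0=K\lambda^{2/3}$, and work on time intervals of length $KT=\rho_0/\lambda$. By Lemma 3.2(a), the operator $1_{E_s}\Gamma e^{-i(s-s')P_0}\Gamma1_{E_{s'}}$ has $L^2$ norm
$$\lesssim\min\big(1,V(\lambda/|s-s'|)^{d/2}\big)+V\rho_0^d.$$
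Since $dp>4$ and $\kappa\ge\kappa_0$, the integral of the $\frac p2$-th power of this bound is
$$\lesssim T\kappa^{-2}+KT(K/\kappa)^{dp/2}\lesssim T\kappa^{-2}=\lambda V^{pa}.$$
By $TT^*$, Duhamel's formula and (4), $\|1_EU\|^p_{L^pL^2}\lesssim\lambda V^{pa}$ on each interval. Summing over the $O((KT)^{-1})$ intervals gives (11).

*Case $\kappa\le\kappa_0$.* We use (7). The scales with $\beta\le1$ are covered by (10) and Hölder's inequality. For $\beta\ge1$, apply Proposition 3.4 with $n\in\{d,d-1\}$ and both Lebesgue exponents equal to $2+\frac4n$, which lies in $[p,4]$. Hölder's inequality gives
$$\|1_EW_\ell\|_{L^pL^2}\lessapprox V^a\lambda^{4/(3p)}\Theta_n,\qquad \Theta_n^{\,n+2}=\kappa^{d((n+2)a-1)}\beta^{d-n}N_\ell^{-1}.$$
The exponents of $\kappa$ are nonnegative because $p\le2+\frac2d$. Multiply the two identities and use $\beta/N_\ell^2=T$:
$$\min(\Theta_d,\Theta_{d-1})^{2d+3}\le\kappa_0^{(4d+6-2dp)/p}\,T.$$
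The right side is at most $K^{-(2d+3)/p}$ exactly when
$$K^{dp(6d+5-2dp)/(dp-4)}\le\lambda^{p/3},$$
that is, when $K\le\lambda^{\gamma_2}$. This proves (11) and Theorem 2.2. ∎

## 4. A metric with a pulse that does not spread

We work on $\mathbb T\times\mathbb R^{d-1}$, $\mathbb T=\mathbb R/\mathbb Z$, with coordinates $(z,x)$. Let $e$ be the first basis vector of $\mathbb R^{d-1}$. We keep $T=\lambda^{-1/3}$ and $a=\frac12-\frac1q$; other letters are reassigned. For $0<\delta<\frac1{100}$ put
$$w=\lambda^{-2/3},\quad R=\lambda^\delta,\quad\eta=\lambda^{-2\delta},\quad\ell=\lambda^{-1/5+\delta},\quad J=\lfloor\lambda^{3/5-4\delta}\rfloor.$$

**Proposition 4.1.** *For each $\delta$ and all large $\lambda$, there are a smooth metric $G$ and a smooth function $u(t,z,x)$ with these properties.*

1. *Outside $\{|x|\le\lambda^{-1/3}\}$, $G$ is Euclidean and $u=0$. Everywhere, $|G-\mathrm{Id}|\le C_0\lambda^{-1/3}$ and $|\nabla G|\le C_0$, where $C_0$ depends only on $d$.*
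2. *For all $t$, $\|u\|_2+\lambda^{-2}\|\Delta_Gu\|_2\le C_\delta$ and $\|(i\partial_t+\Delta_G)u\|_2\le\lambda^{-10}$.*
3. *The modulus $|u|$ is periodic in $t$, with period $O(1/\lambda)$. During a proportion $c_\delta>0$ of each period, $\|u(t)\|_q\ge c_\delta(Jw^{1-d})^a$ for all $q\ge2$.*

*Proof of Theorem 1.2.* Embed $\mathbb T\times\{|x|<1\}$ in $M$, and take a smooth metric on $M$ which is Euclidean near $x=0$. Choose $\delta_\nu\to0$. Then choose $\lambda_\nu\to\infty$ so fast that $C_{\delta_\nu}$ and $1/c_{\delta_\nu}$ are at most $\lambda_\nu^{\delta_\nu}$. Insert the metrics of Proposition 4.1 in disjoint translated tubes converging to $x=0$. By property 1, the resulting metric is Lipschitz, and it is smooth off that circle.

By property 2 and Duhamel's formula, $u_\nu(t)-e^{it\Delta_G}u_\nu(0)$ is $O(\lambda_\nu^{-10})$ in $L^2$ on $I$. Its Laplacian is $O(\lambda_\nu^{2+o(1)})$ in $L^2$. So it tends to zero in $H^1\subset L^q$.

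For $0\le\sigma\le1$, we have $\|u_\nu(0)\|_{H^\sigma}\le\lambda_\nu^{\sigma+o(1)}$. By property 3,
$$\|u_\nu\|_{L^p(I,L^q)}\ge\lambda_\nu^{a(\frac35+\frac23(d-1))-o(1)}=\lambda_\nu^{\sigma_*-o(1)}.$$
Thus (1) fails for $\sigma<\sigma_*$. ∎

We now prove the proposition. Fix an integer $N$, large in terms of $\delta$ and $d$. A quantity is *small* if it is $O(\lambda^{C-\delta N})$ with $C=C(d)$. We construct solutions of $-\Delta_Gu=k^2u$ up to small errors, for $|k-\lambda|\le2\ell^{-3}$. Put $\kappa=k/\lambda$.

### 4.1. Guides, couplers and delays

The metric will be $G=(1+V)G_0$, with $G_0$ flat on the support of our functions. With $u=(1+V)^{-(d-2)/4}F$, the equation becomes, in flat coordinates,
$$\big(-\Delta+Q-k^2(1+V)\big)F=0,\qquad Q=\frac{\Delta(1+V)^{(d-2)/4}}{(1+V)^{(d-2)/4}}.\tag{12}$$

**Guides.** Fix a radial function $0\le V_0\in C_c^\infty(\mathbb R^{d-1})$ such that $-\Delta-V_0$ has a negative eigenvalue. A straight guide is $V=wV_0(y)$, where $y=x/w$. Then $w^2Q=O(w)$ in $C^\infty_y$.

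Let $\mu(\kappa)<0$ be the lowest eigenvalue of $-\Delta_y-\kappa^2V_0+w^2Q$, and $\psi_\kappa>0$ its normalized eigenfunction, which decays exponentially. The *guided mode* $e^{i\beta z}\psi_\kappa(y)$ solves (12) when $\beta^2=k^2-w^{-2}\mu(\kappa)$. We have
$$\partial_k^j(\beta-k)=O(\lambda^{1/3-j}).$$
Cutting the mode off at $|y|\approx R/2$ makes a small error.

We use two guides, at $y=\pm Re$, and describe a wave by the vector in $\mathbb C^2$ of its amplitudes on them. Let $S_1,S_2,S_3$ be the Pauli matrices.

**Lemma 4.2 (couplers).** *There is a choice of $V$ on a $z$-interval of length $\ell_c=O(\lambda^{-1/3+3\delta})$, with $|V|\le C_0w$ and $|\nabla V|\le C_0$, which consists of the two straight guides near both ends and has the following property. Every incoming combination of guided modes extends, up to small errors, to a solution of (12). The outgoing amplitudes are obtained by applying*
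$$e^{i\gamma_c(k)}\exp(i\alpha(k)S_1).$$
*Here $\alpha,\gamma_c$ are real, $\alpha(\lambda)\in\frac\pi4+2\pi\mathbb Z$, and the $j$-th derivatives of $\alpha$ and $\gamma_c-k\ell_c$ are $O(\lambda^{3\delta-j})$.*

*Proof.* Put $t=\eta z/T$ and
$$V=wV_0(y-h(t)e)+wV_0(y+h(t)e).$$
Here $t$ runs over an interval of length $O(R)$. The function $h$ has bounded derivatives, decreases from $R$ to a large fixed constant $h_0$, and returns to $R$. It is constant near both ends and on a middle interval.

For $F=e^{ikz}f$, equation (12) reads
$$\big(2\kappa\eta D_t+T^2(\eta D_t)^2+H(t)\big)f=0,\qquad H=-\Delta_y-\kappa^2V/w+w^2Q.$$
The operator $H$ preserves parity in $y_1$. As $h\to\infty$, the negative spectrum in each parity class converges to that of a single well, by localization near the two wells. So if $h_0$ is large, each class has a simple lowest eigenvalue $\mu_\pm(t)\le-c$, uniformly separated from the rest of the spectrum. Let $a_0$ be the corresponding real normalized eigenfunction.

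In each class we seek
$$f=\exp\Big(\frac i\eta\int\vartheta\,dt\Big)\sum_{j\le N}\eta^ja_j,\qquad\vartheta=\sum_{j\le N}\eta^j\vartheta_j.$$
Let $\vartheta_0$ be the bounded real root of $2\kappa\vartheta_0+T^2\vartheta_0^2+\mu_\pm=0$. The equation of order $j\ge1$ is
$$(H-\mu_\pm)a_j+2(\kappa+T^2\vartheta_0)\vartheta_ja_0=b_j,$$
where $b_j$ is a polynomial in the earlier terms and their $t$-derivatives. Projection on $a_0$ determines $\vartheta_j$, and the spectral gap determines $a_j\perp a_0$.

All these terms are uniformly smooth in $(t,\kappa)$. They decay exponentially away from the wells, as one sees by inverting $-\Delta_y-\mu_\pm$. For $j\ge1$ they vanish where $h$ is locally constant. Since $\langle\partial_ta_0,a_0\rangle=0$, we have $\vartheta_1=O(T^2)$, so the exponential factor has modulus $1+o(1)$. After a cutoff at $|y|\approx2R$, the error in (12) is small.

At $h=R$, the eigenvalues and eigenfunctions are $\mu(\kappa)$ and $2^{-1/2}(\psi_\kappa(y-Re)\pm\psi_\kappa(y+Re))$, up to $O(e^{-cR})$. The flux $\operatorname{Im}\int\bar F\partial_zF\,dx$ is constant up to a small error. Hence the even and odd combinations are multiplied, up to small errors, by $e^{i\gamma_\pm}$, where
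$$\gamma_\pm=k\ell_c+\eta^{-1}\operatorname{Re}\int\vartheta\,dt.$$
Take $\gamma_c=\frac12(\gamma_++\gamma_-)$ and $\alpha=\frac12(\gamma_+-\gamma_-)$.

Finally, $\mu_--\mu_+\ge c>0$ at $h=h_0$. Lengthening the middle interval by at most 1 therefore lets us prescribe $\alpha(\lambda)$ modulo $2\pi$. ∎

**Delays.** Over a $z$-interval of length $\ell$, let the two guides follow the curves
$$x=\pm\big(Rw+h_\pm\ell^2\chi(z/\ell)\big)e,$$
where $0\le\chi\in C_c^\infty((0,1))$ is fixed and nonzero. With $0\le h_\pm\le C_0$, their lengths $\ell_\pm$ can be any numbers in $[\ell,\ell+10\ell^3]$. Their curvatures $c(\varsigma)$, as functions of arclength $\varsigma$, satisfy $c=O(1)$ and $c'=O(1/\ell)$.

In normal coordinates $(\varsigma,\tilde x)$ along either curve, the Euclidean metric is $(1-c\tilde x_1)^2d\varsigma^2+d\tilde x^2$. Define $G_0$ by multiplying $c\tilde x_1$ by a cutoff which vanishes for $|\tilde x|\le Rw/2$ and equals 1 for $|\tilde x|\ge3Rw/4$. The two modified regions are disjoint. Put $V=wV_0(\tilde x/w)$.

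Then $G-\mathrm{Id}=O(Rw)$ and $\nabla G=O(1)$, uniformly in $\delta$. Each guide is now isometric to a straight one. So this section acts on amplitudes by $\operatorname{diag}(e^{i\beta\ell_+},e^{i\beta\ell_-})$.

Let $\beta_0=\beta(\lambda)$. Choose $\ell_*\in(2\pi/\beta_0)\mathbb Z$ with $\ell_*/\ell^3\to1$, and put $\zeta=\ell_*(k-\lambda)$. For $\epsilon\in\{-1,0,1\}$ and bounded $\theta$, take
$$\ell_\pm=\ell+5\ell^3\pm(\epsilon\ell_*+\theta/\beta_0).$$
A coupler followed by this delay is called a *stage*. Its matrix is a scalar phase independent of $\theta$, times a matrix in $SU(2)$. As $\lambda\to\infty$, the latter converges, smoothly in $\theta$ and in $|\zeta|\le1$, to
$$\exp\big(i(\theta+\epsilon\zeta)S_3\big)\,\mathsf C,\qquad \mathsf C=\exp(i\pi S_1/4).\tag{13}$$

### 4.2. Cancelling the dispersion

Let $\mathcal G$ be the finite dimensional Lie group of $N$-jets at $\zeta=0$ of $SU(2)$-valued functions. The next lemma uses the standard bracket argument of control theory.

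**Lemma 4.3.** *There are $m$, numbers $\epsilon_1,\dots,\epsilon_m\in\{-1,0,1\}$ and $\theta^0\in\mathbb R^m$ with the following property. The map from $\mathbb R^m$ to $\mathcal G$,*
$$\theta\mapsto\prod_{j=1}^m\exp\big(i(\theta_j+\epsilon_j\zeta)S_3\big)\mathsf C,$$
*takes the value $\mathrm{Id}$ at $\theta^0$ and is a submersion there.*

*Proof.* Let $\mathcal S$ be the set of all finite products of matrices (13). Since $\mathsf C^8=\mathrm{Id}$, it contains $\mathsf C^{\pm1}$ and every $\exp(i(\theta+\epsilon\zeta)S_3)$. So it is a group. It contains the one-parameter groups generated by
$$X_1=iS_3,\qquad X_2=iS_2,\qquad X_3=e^{i\zeta S_3}\,iS_2\,e^{-i\zeta S_3}=iS_2+2i\zeta S_1+O(\zeta^2).$$
Each of them is obtained by varying a single $\theta_j$ in a fixed product.

The elements $X_1,X_2$ generate $\mathfrak{su}(2)$. Brackets with $X_3-X_2$ give $\zeta\,\mathfrak{su}(2)$ modulo $\zeta^2$. Iterating gives $\zeta^j\mathfrak{su}(2)$ modulo $\zeta^{j+1}$ for every $j$. So the $X_i$ generate the Lie algebra of $\mathcal G$.

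The span of the elements $\operatorname{Ad}(g)X_i$, $g\in\mathcal S$, contains the $X_i$ and is invariant under each $\operatorname{ad}X_i$. It is therefore the whole algebra. Choose a basis $\operatorname{Ad}(g_l)X_{i_l}$. Then $\prod_lg_l\exp(t_lX_{i_l})g_l^{-1}$ equals the identity at $t=0$ and is a local diffeomorphism there. Writing it as a product of matrices (13) proves the lemma. ∎

Form a *period* from a straight section of length between $\ell$ and $2\ell$, followed by these $m$ stages. Choose the length of the straight section so that the period has $z$-length $1/n$ with $n$ an integer. Then $n\ell\approx1/m$. Repeating the period $n$ times defines a metric on $\mathbb T\times\mathbb R^{d-1}$ with property 1.

The matrix of a period is $e^{i\Phi(k)}S(\theta,\zeta)$ with $S\in SU(2)$. The phase $\Phi$ is independent of $\theta$, and
$$\Phi(k)=(n^{-1}+5m\ell^3)k+\Phi_1(k),\qquad\Phi_1^{(j)}=O(\lambda^{1/3-j}).$$
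Choose $b_0$ and $b$ so that
$$\varphi(k)=b_0+bk^2-\Phi(k)$$
vanishes to second order at $k=\lambda$. Then $b=(1+o(1))/(2n\lambda)$. At $\zeta=0$,
$$\partial_\zeta^2\varphi=O(\ell_*^{-2}\ell/\lambda)=O(\lambda^{-5\delta}),\qquad \partial_\zeta^j\varphi=O(\lambda^{1/3-2j/5})\quad(j\ge3),$$
and the same bounds hold for $|\zeta|\le1$. Thus the jet of $\exp(i\varphi S_3)$ tends to the identity of $\mathcal G$.

The jet of $S(\theta,\cdot)$ converges, in $C^1$ with respect to $\theta$, to the map of Lemma 4.3. By the inverse function theorem, for large $\lambda$ we can fix $\theta$ near $\theta^0$ so that $S(\theta,\cdot)$ and $\exp(i\varphi S_3)$ have the same $N$-jet. For $|\zeta|\lesssim\lambda^{-\delta}$ their difference is then small.

For such $k$, a period maps the amplitudes $(1,0)$ to
$$\big(e^{i(b_0+bk^2)},\,0\big)\tag{14}$$
up to a small error. The phase is now an affine function of the energy $k^2$.

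### 4.3. Proof of Proposition 4.1

The solutions of $n(b_0+bE)\in2\pi\mathbb Z$ form an arithmetic progression with step $\omega=2\pi/(nb)\approx\lambda$. Take $E_j=E_0+j\omega$, $1\le j\le J$, in this progression, with $|E_0-\lambda^2|\le\omega$. The numbers $k_j=\sqrt{E_j}$ satisfy $|\zeta|\lesssim\lambda^{-\delta}$.

On the $r$-th period, take the approximate solution with incoming amplitudes $(e^{ir(b_0+bE_j)},0)$. By (14) and the choice of $E_j$, these pieces match all around $\mathbb T$ up to small errors. A partition of unity glues them into a function $e_j$ such that
$$\|e_j\|_2^2\approx w^{d-1},\qquad\|(\Delta_G+E_j)e_j\|_2\ \text{ is small}.$$
By the symmetry of $\Delta_G$, the products $\langle e_i,e_j\rangle$ are small for $i\ne j$. So, for $N$ large, the function
$$u=(Jw^{d-1})^{-1/2}\sum_{j=1}^Je^{-itE_j}e_j$$
has property 2. Its modulus has period $2\pi/\omega=nb\approx1/\lambda$.

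Consider the straight section of the $r$-th period, with local coordinate $z'\in[\ell/4,3\ell/4]$. Within distance $w$ of the axis of the upper guide, $e_j$ is, up to a small error, a positive function bounded below times
$$\exp i\big(r(b_0+bE_j)+\beta(k_j)z'\big).$$
We have
$$\beta(k_j)=\beta(k_0)+\dot\beta j\omega+O(J^2/\lambda),\qquad\dot\beta=\frac{1+o(1)}{2\lambda},$$
and $\ell J^2/\lambda\le\lambda^{-7\delta}$. Up to a term independent of $j$, the phase of the $j$-th term of $u$ is therefore
$$j\omega(rb+\dot\beta z'-t)+o(1).$$

Suppose that $t\equiv rb+\dot\beta z_t$ modulo $nb$, for some $r$ and some $z_t\in[\ell/3,2\ell/3]$. Such times fill a proportion $\approx\dot\beta\ell/b\approx1/m$ of the period. For $|z'-z_t|\le c/J$, all the phases lie within $\pi/4$ of a common value. Hence
$$|u(t)|\gtrsim(Jw^{1-d})^{1/2}$$
on a set of measure $\gtrsim w^{d-1}/J$. This gives property 3. ∎

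Whether $\sigma_*$ is also the critical loss for $p$ close to 2 in dimensions 2, 3 and 4 remains open.
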